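\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{lemmaA}[theoremA]{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sect}{\operatorname{Sect}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{Scal}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
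\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{The closed Riemannian extension problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Riemannian manifold with convex boundary and negative sectional curvature is a domain in a \emph{closed} negatively curved manifold of the same dimension. Nothing is assumed on the dimension or on the topology of the boundary. There are three groups of results: (1) the closed extension can be chosen to keep any strict upper bound on the sectional curvature, and to retract onto the given manifold; (2) for convex domains of pinched negatively curved manifolds it keeps both curvature bounds, up to an arbitrarily small error; (3) a characterization of the compact manifolds with strictly convex boundary that have a closed extension with Anosov geodesic flow. The main tool is a relative form of Riemannian hyperbolization, valid for all boundaries, for which we give a short and complete proof.
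\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(M,g)$ be a Riemannian manifold with smooth boundary which satisfies a curvature bound. S.~Pigola and G.~Veronelli, \cite{PV}, asked when $M$ is a domain in a complete manifold without boundary obeying the same bound. They found obstructions, and they obtained existence results when $\partial M$ is convex. If $M$ is compact, the best outcome is a compact ambient manifold, because then the theory of closed manifolds can be applied to $M$. For the conditions $\ric>0$ and $\scal>0$ this is indeed the outcome: one enlarges $M$ slightly, doubles it and smooths the seam, following G.~Perelman, \cite{Per}, and M.~Gromov and H.~B.~Lawson, \cite{GL}. The method works because doubling along a convex boundary creates positive curvature, and for the same reason it fails under an upper bound on the sectional curvature. In that case the extension of \cite{PV} is obtained by attaching an infinite cylinder, and it is asked there whether the added part must have this form. W.~Wang and J.~Zhu, \cite{WZ}, have recently weakened the convexity assumption and shown that $1$-handles can be attached to the cylinder. Their extensions are again open, with infinite volume.\smallskip

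To find a closed extension of negative curvature is a problem of another kind. The added part cannot be prescribed, since the result has to be aspherical, and closed negatively curved manifolds are hard to produce in high dimensions. Some cases are known. R.~Brooks, \cite{Br}, proved that a convex cocompact Kleinian group is contained in a cocompact one after a small deformation. D.~Chen, A.~Erchenko and A.~Gogolev, \cite{CEG}, treated boundaries made of spheres, which can be matched with large balls in a closed hyperbolic manifold. Motivated by inverse problems, they worked with the Anosov property of the geodesic flow in place of negative curvature. For arbitrary boundaries there are the reflection trick of M.~Davis, \cite{Da}, and relative hyperbolization, \cite{DJW,Be1}. These embed aspherical manifolds with boundary into closed aspherical manifolds, but they do not extend a Riemannian metric.

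\begin{definition}
An extension of $(M,g)$ is a Riemannian manifold of the same dimension in which $M$ is isometrically embedded. It is a closed extension if it is compact and has no boundary.
\end{definition}

We consider the following questions.

\begin{problem}[closedness]\label{p1}
Let $(M,g)$ be compact, with convex boundary and $\sect_g<C$. Does it have a closed extension with $\sect<C$?
\end{problem}

\begin{problem}[pinching]\label{p2}
Let $M$ be a compact domain with convex boundary in a complete manifold with $-b^2\le\sect\le-a^2<0$. Does it have a closed extension with almost the same two bounds?
\end{problem}

\begin{problem}[dynamics]\label{p3}
Which compact manifolds with strictly convex boundary have a closed extension with Anosov geodesic flow?
\end{problem}

All three are solved here, in every dimension.\smallskip

\noindent - In Part 1 we answer Problem \ref{p1} in the affirmative (Theorem \ref{th-main} and Corollary \ref{cor-closed}). The main step is the construction of a compact, almost hyperbolic \emph{cap} for any manifold that bounds (Theorem \ref{th-cap}).\smallskip

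\noindent - In Part 2 we answer Problem \ref{p2} in the affirmative (Theorem \ref{th-pinched}), and we give applications to totally geodesic boundaries and submanifolds.\smallskip

\noindent - In Part 3 we show that the evident necessary conditions in Problem \ref{p3} are sufficient (Theorem \ref{th-anosov}). This removes the restriction on the topology of the boundary from the theorem of \cite{CEG}.\smallskip

The caps are built from known ideas. The hyperbolic blocks are those of R.~Charney and M.~Davis, \cite{CD}. The principle that a cone singularity with a very wide neighborhood can be smoothed with almost constant curvature is due to Gromov and W.~Thurston, \cite{GT}, in codimension two, and to P.~Ontaneda, \cite{On}, in general. Ontaneda's work is the closest to ours. It also covers isolated singular points, and so yields caps, under a vanishing hypothesis on the Whitehead group of the link in high dimensions. This was used in \cite{On,Be2} to construct cusps. We need no such hypothesis, and we do not use the results of \cite{On}. Our proof is much shorter because the metric is smoothed on Euclidean cones, where the structures involved are plain products and every scale is available. The hyperbolic metric is then given by one formula.

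\part{Existence of closed extensions}

Throughout, $M$ is connected and has dimension $m\ge2$. Its boundary may be disconnected. It is \emph{convex} (resp.\ \emph{strictly convex}) if the shape operator $A=D\nu$ of the outward unit normal $\nu$ satisfies $A\ge0$ (resp.\ $A>0$). This is the notion used in \cite{PV}, where the opposite sign convention is adopted.

\begin{theoremA}\label{th-main}
Let $(M,g)$ be a complete Riemannian manifold with compact convex boundary $\Sigma\ne\emptyset$ and $\sect_g<C$, where $C\in\R$. Let $Q$ be any compact manifold with $\partial Q=\Sigma$. Then $(M,g)$ has a complete extension $(N,g_N)$ without boundary such that $\sect_{g_N}<C$, the added part $W=\overline{N\setminus M}$ is compact, and the identity of $\Sigma$ extends to a continuous map $W\to Q$.
\end{theoremA}

Clearly no compact part can be added unless some $Q$ exists. When $M$ is compact we may take $Q=M$.

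\begin{corollaryA}\label{cor-closed}
Every compact Riemannian manifold $(M,g)$ with convex boundary and $\sect_g<C$ has a closed extension with $\sect<C$ which retracts onto $M$.
\end{corollaryA}

The added part is supplied by the next result.

\begin{theoremA}\label{th-cap}
Let $Q$ be a compact smooth $m$-manifold with boundary $\Sigma\neq\emptyset$, let $\gamma$ be a Riemannian metric on $\Sigma$ and let $\e>0$. For every sufficiently large $r_0$ there is a compact Riemannian $m$-manifold $W$, with $\partial W=\Sigma$, such that:
\begin{itemize}
\item[(a)] $|\sect_W+1|<\e$;
\item[(b)] $\partial W$ has a collar isometric to $\big([r_0,r_0+1)\times\Sigma,\ dr^2+\sinh^2 r\,\gamma\big)$;
\item[(c)] the identity of $\Sigma$ extends to a continuous map $W\to Q$, and $W$ is orientable if $Q$ is.
\end{itemize}
\end{theoremA}

\section{The construction of almost hyperbolic caps}

We cone off the boundary of $Q$, cut the resulting space into cubes, and replace each cube with a large hyperbolic manifold with right-angled corners. The singularities that appear are described by finitely many cones, which do not depend on the hyperbolic manifold. We smooth these cones first.

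\subsection{Preliminaries on cubes and smoothings}

Triangulate $Q$ smoothly and attach the cone over $\Sigma$, with a single apex $o$. Let $K$ be the barycentric subdivision of this complex. Sending the barycenters of the $j$-simplices to the vertex $v_j$ of the standard simplex $\Delta^m$ defines a map $K\to\Delta^m$ which is injective on each simplex. Now regard $\Delta^m$ as the cone from $v_0$ over the barycentric subdivision of the opposite facet. Identify it piecewise linearly with $[0,1]^m$ by sending $v_0$ to the origin and the barycenter of $\{v_j\}_{j\in J}$ to $\sum_{j\in J}e_j$, for $\emptyset\ne J\subset\{1,\dots,m\}$. Each face of $\Delta^m$ becomes a union of faces of the cube. Thus $K$ is a finite union of copies of $[0,1]^m$, glued along faces by the identity map, and the coordinates define a map
\[
x=(x_1,\dots,x_m):K\to[0,1]^m.
\]
The faces of these cubes are the \emph{cells} of $K$. The point $o$ is one of them.

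For a cell $\s$, let $I(\s)$ be the set of indices $i$ such that $x_i$ is constant on $\s$. Its cardinality is the codimension of $\s$. The \emph{normal cone} $C_\s$ is the union of the orthants $[0,\infty)^{I(\s)\setminus I(\tau)}$, one for each cell $\tau\supset\s$, glued according to the inclusions of the cells. It carries dilations, coordinates $t_i\geq0$ for $i\in I(\s)$, and the functions
\[
\rho=\Big(\sum t_i^2\Big)^{1/2},\qquad \|\cdot\|=\max t_i .
\]
We set $L_\s=\{\rho=1\}$, $V_\s(\ell)=\{\|\cdot\|<\ell\}$ and $\Omega_\s(\ell)=\{\|\cdot\|>\ell\}$. The product $V_\s(1/2)\times\inte\s$ is an open subset of $K$, on which $t_i$ equals $x_i$ or $1-x_i$.

Since $K\setminus\{o\}$ is a PL manifold, for $\s\ne o$ the cone $C_\s$ is a PL manifold and the sets $\{\|\cdot\|\le\ell\}$ are PL balls. By uniqueness of regular neighborhoods, we may identify $Q$ piecewise linearly with $K\setminus V_o(1/4)$. Then, for $\ell>1/4$, the subset $\{1/4\le\|\cdot\|\le\ell\}$ of $C_o$ is PL homeomorphic to $\Sigma\times[0,1]$.

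Write $\s\prec\tau$ if $\s$ is a facet of $\tau$. In this case $I(\s)=I(\tau)\cup\{i\}$, and $C_\s$ contains the open \emph{sector} $(0,\infty)\times C_\tau$, whose first coordinate is $s=t_i$. The sets $(\ell,\infty)\times C_\tau$, $\s\prec\tau$, cover $\Omega_\s(\ell)$. Each component of the intersection of two of them has the form $(\ell,\infty)^2\times C_{\tau'}$, where $\tau'$ has both cells as facets. This gives the following \emph{patching principle}, valid for smooth structures, for metrics and for self-maps.

\begin{itemize}
\item[(P)] Suppose that a structure is given on $C_\tau$ for all $\tau\supsetneq\s$, and that on each $(\ell,\infty)\times C_{\tau'}\subset C_\tau$ it is the product of the standard structure of the interval with the structure of $C_{\tau'}$. Then the product structures on the sets $(\ell,\infty)\times C_\tau$, $\s\prec\tau$, fit together to a structure on $\Omega_\s(\ell)$.
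\end{itemize}

A \emph{smoothing} of a PL manifold is a smooth structure for which some triangulation in the PL structure is a smooth triangulation. We use two classical facts, which hold in all dimensions; see \cite{Mu} and \cite[Part I]{HM}. The second one is the relative Cairns--Hirsch product theorem, localized by means of the theorem that concordance implies isotopy.

\begin{itemize}
\item[(S1)] A smoothing of a PL ball is diffeomorphic to the standard ball. A smoothing of $L\times[0,1]$, with $L$ closed, is a smoothly trivial cobordism. The same holds for smoothings with corners, after the corners are rounded.
\item[(S2)] Let $V$ be a PL manifold without boundary, $Z\subset V$ a compact set, $Z'$ a compact neighborhood of $Z$, and $O$ an open cube. Let a smoothing of $V\times O$ be given which on $(V\setminus Z)\times O$ is a product with the standard structure of $O$. Then it can be modified on a compact subset of $Z'\times O$ so as to become a product on $V\times O'$, for some smaller concentric cube $O'$.
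\end{itemize}

\subsection{The proof of Theorem \ref{th-cap}}

The proof rests on three lemmas, concerning the smooth structure, the metric and the hyperbolic block. The first is a relative version of the normal smoothings of \cite{On2}.

\begin{lemmaA}\label{lem-smooth}
The cones $C_\s$, $\s\ne o$, and the punctured cone $C_o\setminus\{0\}$ have smooth structures with the following properties.
\begin{itemize}
\item[(a)] Every sector $(0,\infty)\times C_\tau\subset C_\s$ has the product structure.
\item[(b)] If $\s\ne o$ has codimension $c$, there is a diffeomorphism $C_\s\to\R^c$ which commutes with dilations and carries $\rho$ to the Euclidean norm.
\item[(c)] $C_o\setminus\{0\}=(0,\infty)\times L_o$ smoothly, and there is a diffeomorphism $\Sigma\to L_o$ which is homotopic in $C_o\setminus\{0\}$ to the inclusion of $\Sigma=\{\|\cdot\|=1/4\}$.
\end{itemize}
\end{lemmaA}

From now on $L_o$ is identified with $\Sigma$ by this diffeomorphism. A manifold is called hyperbolic if it is locally isometric to some $\HH^k$, $k\geq0$.

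\begin{lemmaA}\label{lem-metric}
Given $\e>0$ and a sufficiently large $r_0$, there are $T>\sinh(r_0+1)$ and smooth metrics $h_\s$ on the manifolds of Lemma \ref{lem-smooth} such that:
\begin{itemize}
\item[(a)] $h_\s=ds^2+h_\tau$ on $(T/2,\infty)\times C_\tau$, whenever $\s\prec\tau$;
\item[(b)] $h_o=d\rho^2+\rho^2\gamma$ for $\rho\le\sinh(r_0+1)$;
\item[(c)] if $(F,g_F)$ is hyperbolic and $\dim F=\dim\s$, then
\begin{equation}\label{G}
G_\s=(1+\rho^2)\,g_F+h_\s-\big(d\sqrt{1+\rho^2}\big)^2
\end{equation}
is a Riemannian metric on $F\times C_\s$ with $|\sect+1|<\e$. For $\s=o$ this is asserted on $\{\rho\ge\sinh r_0\}$.
\end{itemize}
\end{lemmaA}

The third lemma provides Charney--Davis blocks of large width; compare \cite{CD,On}.

\begin{lemmaA}\label{lem-block}
For every $D>0$ there are a closed orientable hyperbolic manifold $Y=\HH^m/\Gamma$ and disjoint $\Gamma$-invariant families $\cW_1,\dots,\cW_m$ of hyperplanes, with $\Gamma$-invariant coorientations, such that:
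\begin{itemize}
\item[(a)] two distinct hyperplanes of these families either have distance greater than $D$, or belong to different families and meet orthogonally;
\item[(b)] the points lying on $m$ of the hyperplanes form exactly one $\Gamma$-orbit.
\end{itemize}
\end{lemmaA}

We prove the lemmas in this order and then assemble the cap.

\begin{proof}[Proof of Lemma \ref{lem-smooth}]
\textit{Step 1.} We first modify the smoothing of $Q\subset K$. Call a smoothing \emph{split} at a point $p$ if near $p$ it is a product with respect to all the coordinates $x_j$ that equal $1/2$ at $p$. This is an open condition on $p$. We claim that the smoothing can be made split everywhere without changing it near $\Sigma$.

Let $0\le c\le m-1$, and suppose that it is split at all points having fewer than $c$ coordinates different from $1/2$. The points with exactly $c$ such coordinates form the disjoint union of the sets $V_\s(1/2)\times\{p_\s\}$, where $\s$ has codimension $c$ and center $p_\s$. The frontier of such a set is compact and consists of points already treated. Hence there are a compact $Z\subset V_\s(1/2)$ and a cube $O\subset\s$ centered at $p_\s$ such that the smoothing of $(V_\s(1/2)\setminus Z)\times O$ is locally, and therefore globally, a product with $O$. Fix $Z'$ as in (S2). Shrink $O$ so that $Z'\times\overline O$ misses $\overline{V_o(1/4)}$ and contains no point with at most $c$ coordinates different from $1/2$, except those of $Z'\times\{p_\s\}$. Applying (S2) to each $\s$ in turn completes the inductive step. For $c=m$ there is no condition, so the claim holds.

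Each $V_\s(1/2)\times\{p_\s\}$ is now a smooth submanifold. Here and below we remove $V_o(1/4)$ when $\s=o$. By compactness there is $\ell<1/2$ such that the induced smoothings are products on all the sets $(\ell,1/2)\times V_\tau(1/2)$, $\s\prec\tau$. Using (P) and induction on the codimension, we prolong them to smoothings $\alpha_\s$ of $C_\s$ which are products on all the sets $(\ell,\infty)\times C_\tau$.\smallskip

\noindent\textit{Step 2.} The structures $\alpha_\s$ need not be invariant under dilations. By induction on the codimension we construct structures $\beta_\s$ as in the statement and, for $\s\ne o$, diffeomorphisms
\[
\Theta_\s:(C_\s,\alpha_\s)\to(C_\s,\beta_\s)
\]
together with homotopies from $\Theta_\s$ to the identity of $C_\s$. We require that, for $\ell$ large, both $\Theta_\s$ and its homotopy be the product of the identity with the corresponding object for $\tau$ on each $(\ell,\infty)\times C_\tau$. In codimension $0$ the cone is a point.

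Let $\s$ have codimension $c\ge1$. By (P) with $\ell=0$, the $\beta_\tau$ define a smooth structure $\beta$ on $C_\s\setminus\{0\}$. Looking at the sectors, we see that the dilations act smoothly and that $\rho^2=s^2+\rho_\tau^2$ is smooth. Hence $(C_\s\setminus\{0\},\beta)=(0,\infty)\times L_\s$. For a large $\ell$, the maps $\id\times\Theta_\tau$ and their inverses patch to a diffeomorphism
\[
\Theta:(\Omega_\s(\ell),\alpha_\s)\to(\Omega_\s(\ell),\beta),
\]
which is homotopic to the identity of $\Omega_\s(\ell)$. It maps every $\Omega_\s(\ell')$, $\ell'\geq\ell$, onto itself, so it preserves $\|\cdot\|$.

We now work in the structure $\alpha_\s$. The set $P=\{\|\cdot\|\le3\ell\}$ is a smooth manifold with corners. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,2\ell]$ and $\chi=1$ on $[3\ell,\infty)$. The vector field $\xi=\sum_i\chi(t_i)\,\partial/\partial t_i$ is smooth and points out of $P$ along the faces $t_i=3\ell$. Its flow lines from these faces go to infinity and fill the exterior of $P$. The smooth function $\varrho=\rho\circ\Theta$ satisfies
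\[
\|\cdot\|\le\varrho\le\sqrt m\,\|\cdot\|,\qquad \partial\varrho^2/\partial t_i=2t_i\ \text{ where } t_i>\ell .
\]
So each of these flow lines crosses $S=\{\varrho=4m\ell\}$ exactly once, and transversally. Consequently the compact region $B$ enclosed by $S$ is $P$ with its corners rounded.

If $\s\ne o$, then $B$ is a standard ball by (S1), and $\Theta$ identifies its exterior with $[4m\ell,\infty)\times L_\s$. By uniqueness of collars there is a diffeomorphism $\Psi:(C_\s,\alpha_\s)\to\R^c$ which equals $\psi\circ\Theta$ outside $B$, where $\psi:C_\s\to\R^c$ is the cone over a diffeomorphism $L_\s\to\mathbb S^{c-1}$. The chart $\psi$ extends $\beta$ to a structure $\beta_\s$ satisfying (a) and (b), and we put $\Theta_\s=\psi^{-1}\circ\Psi$. The homotopy to the identity is already defined outside a compact set, and it extends inside because $C_\s$ is contractible.

If $\s=o$, then by (S1) $B$ is a trivial cobordism from $\Sigma$ to $S$. Composing the resulting diffeomorphism $\Sigma\to S$ with $\Theta$ and with a dilation gives (c).
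\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-metric}]
\textit{Step 1.} Fix $0<\delta<1$. We construct metrics which are products on the sets $(\ell,\infty)\times C_\tau$, for some $\ell$, and have the form
\begin{equation}\label{slow}
h_\s=d\rho^2+\rho^2\gamma_u,\quad u=\log\rho,\qquad |\dot\gamma_u|,\ |\ddot\gamma_u|\le3^{c-m}\delta\,\gamma_u .
\end{equation}
Here $c$ is the codimension of $\s$, the $\gamma_u$ are metrics on $L_\s$, dots denote $u$-derivatives, and the inequalities are between values of quadratic forms. We also require that, for $u$ near $-\infty$, the metric $\gamma_u$ be the round metric given by Lemma \ref{lem-smooth}(b), or the metric $\gamma$ if $\s=o$. In particular $h_\s$ is smooth at the origin when $\s\ne o$.

Let $E$ be the generator of the dilations and let $\cD=\mathcal L_E-2$. A metric $h$ has the form $d\rho^2+\rho^2\gamma_u$ if and only if $h(E,\cdot)=\rho\,d\rho$. In this case $\cD h=\rho^2\dot\gamma_u$ and $\cD^2h=\rho^2\ddot\gamma_u$. On a sector we have $E=s\partial_s+E_\tau$, and hence
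\begin{equation}\label{product}
(ds^2+h_\tau)(E,\cdot)=\rho\,d\rho,\qquad \cD^j(ds^2+h_\tau)=\cD^jh_\tau,\quad j=1,2.
\end{equation}

We argue by induction on $c$, the case $c=0$ being trivial. By (P) and \eqref{product}, the metrics $ds^2+h_\tau$ determine a family $\gamma_u$ on $L_\s$ for $u\geq u_1$, with $u_1$ large. It satisfies the bounds \eqref{slow} with $c-1$ in place of $c$. Choose a smooth $\vartheta:\R\to[u_1,\infty)$ which is constant for $u\le u_1$, equals $u$ for $u\ge u_1+1$, and has $0\le\vartheta'\le1$ and $|\vartheta''|\le2$. The family $\gamma_{\vartheta(u)}$ satisfies \eqref{slow} and is constant for $u\le u_1$. On a long interval to the left of $u_1$, move along the segment joining this constant metric to the prescribed one. Since $L_\s$ is compact, \eqref{slow} persists if the motion is slow enough. The patched metric has been changed only on a bounded set, so the product property holds with a larger $\ell$.\smallskip

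\noindent\textit{Step 2.} Choose $\rho_0>0$ such that all the families $\gamma_u$ are constant for $e^u\le\rho_0$. The curvature of $h_\s$ and the covariant derivative $\nabla\cD h_\s$ are bounded on $C_\s$ (on $\{\rho\geq\rho_0\}$ if $\s=o$). This follows by induction from \eqref{product}, since $h_\s$ is locally of the form $ds^2+h_\tau$ outside a compact set.

Now take $R$ large and replace every family $\gamma_u$ with $\gamma_{u-\log R}$. The new metric, still called $h_\s$, is isometric through a dilation to $R^2$ times the old one. It satisfies \eqref{slow}. It satisfies (b) as soon as $R\rho_0>\sinh(r_0+1)$, and (a) for every $T\ge2R\ell$. On $\{\rho\ge R\rho_0\}$, its curvature and $\nabla\cD h_\s$ tend uniformly to zero as $R\to\infty$.\smallskip

\noindent\textit{Step 3.} Setting $\rho=\sinh r$, we have
\[
G_\s=dr^2+\cosh^2r\,g_F+\sinh^2r\,\gamma_u .
\]
Consider first the region $\rho\le R\rho_0$. If $\s\ne o$ the metric is hyperbolic there. If $\s=o$ it is $dr^2+\sinh^2r\,\gamma$, whose curvature is within $\e$ of $-1$ for $r\ge r_0$, provided $r_0$ is large in terms of $\gamma$ and $\e$.

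In the region $\rho\ge R\rho_0$, write $o(1)$ for quantities that tend uniformly to zero as $R\to\infty$. Put $H=\frac12\gamma_u^{-1}\dot\gamma_u$. The shape operator of the level sets of $r$ is
\[
A=\tanh r\ \id\ \oplus\ \coth r\,(\id+H).
\]
Since $du/dr=\coth r$, the bounds \eqref{slow} show that $A-\id$ and $\partial_rA$ are $O(\delta)+o(1)$, with constants depending only on $m$. Each level set is the Riemannian product of $(F,\cosh^2r\,g_F)$ and of a level set of $\rho$ in $(C_\s,h_\s)$. The latter has shape operator $(\id+H)/\rho=o(1)$ with respect to $h_\s$. By the Gauss equation and Step 2, the intrinsic curvature of the level sets is $o(1)$. Finally, $H$ is the endomorphism associated with $\frac12\cD h_\s$, and this tensor vanishes on the normal direction. So the intrinsic covariant derivative of $H$ is a restriction of $\frac12\nabla\cD h_\s$, and therefore $\nabla A=o(1)$.

The Gauss, Codazzi and Riccati equations now give $|\sect_{G_\s}+1|\le O(\delta)+o(1)$. We choose first $\delta$, then $R$, and then $T$.
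\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-block}]
Let $\cO=\Z[\sqrt2]$. Consider on $\R^{m+1}$ the form $\langle\,,\rangle$ for which the standard basis $e_0,\dots,e_m$ is orthogonal, $\langle e_0,e_0\rangle=-\sqrt2$ and $\langle e_i,e_i\rangle=1$ for $i\ge1$. Its Galois conjugate is positive definite, so the isometries of $\cO^{m+1}$ form a cocompact lattice in $O(m,1)$. Let $\Gamma$ consist of those congruent to the identity modulo an integer $k\geq 3$. If $k$ is sufficiently divisible, then $\Gamma$ is torsion free and lies in the identity component of $O(m,1)$; see \cite{MR}. We recall the reason for the second property. The spin norm has finite image on the finitely generated group of integral isometries of determinant $1$. Each nontrivial square class in this image stays nontrivial in some nonarchimedean completion, and there the spin norm is locally constant. So it is trivial on $\Gamma$ for suitable $k$.

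Let $\cW_i=\{v^\perp: v\in\Gamma e_i\}$, cooriented by $v$. Given $v\in\Gamma e_i$ and $w\in\Gamma e_j$, the number $d=\langle v,w\rangle-\delta_{ij}$ lies in $k\cO$, and its conjugate has absolute value at most $2$. If $d\ne0$, then $|d|\ge k^2/2$, so $v^\perp$ and $w^\perp$ have distance at least $\operatorname{arcosh}(k^2/2-1)$. If $d=0$ and $i\ne j$, they are orthogonal. If $d=0$ and $i=j$, then $v=w$, because the conjugate form is definite. For large $k$ this proves (a), and it shows that the coorientations are well defined.

Suppose that $m$ of the hyperplanes pass through a point. By (a) their normals $v_i\in\Gamma e_i$, $1\le i\le m$, are orthonormal. They span a unimodular sublattice, so $\cO^{m+1}$ has an orthogonal basis $v_0,v_1,\dots,v_m$. Comparing determinants, and multiplying $v_0$ by a unit, we get $\langle v_0,v_0\rangle=-\sqrt2$. Thus $\varphi(e_i)=v_i$, $0\le i\le m$, defines an integral isometry. We choose the sign of $v_0$ so that $\det\varphi=1$. Modulo $k$ we have $v_i\equiv e_i$ and $\langle v_0,e_i\rangle\equiv0$ for $i\ge1$. Hence $\varphi\equiv\operatorname{diag}(\det\varphi,1,\dots,1)$, that is, $\varphi\in\Gamma$. This proves (b).
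\end{proof}

\begin{proof}[Proof of Theorem \ref{th-cap}]
Take $T$ and $h_\s$ from Lemma \ref{lem-metric}, and take $Y$ from Lemma \ref{lem-block} with $D=2\operatorname{arsinh}(2mT)$.\smallskip

\noindent\textit{Step 1: the space.} Let $X$ be the compact manifold with corners obtained by cutting $Y$ open along all the hyperplanes. On $X$, let $t_i$ denote the hyperbolic sine of the distance to the family $\cW_i$. Where $t_i<2T$, the nearest hyperplane of $\cW_i$ is unique. Put $f_i=t_i/4T$ on its positive side and $f_i=1-t_i/4T$ on its negative side, and put $f_i=1/2$ where $t_i\ge2T$. This defines a continuous map $f:X\to[0,1]^m$. The space
\[
\widehat K=\{(q,p)\in X\times K:\ f(q)=x(p)\}
\]
is compact. It is obtained from $K$ by replacing each cube with a copy of $X$.\smallskip

\noindent\textit{Step 2: the charts.} For a cell $\s$, the open face $F_\s=f^{-1}(x(\inte\s))$ of $X$ is hyperbolic, of dimension $\dim\s$. Let $\widehat U_\s\subset\widehat K$ be the preimage of $V_\s(1/4)\times\inte\s$. We claim that
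\begin{equation}\label{chart}
\widehat U_\s\cong F_\s\times V_\s(T),
\end{equation}
in such a way that the two meanings of $t_i$, $i\in I(\s)$, agree.

Indeed, a point $q\in\HH^m$ with $t_i<T$ for $i\in I(\s)$ determines one hyperplane in each of these families. They are mutually orthogonal, so they have a common intersection. Consider the perpendicular segment from $q$ to this intersection. By Lemma \ref{lem-block}(a), any further hyperplane that meets the segment is orthogonal to all the previous ones, and hence contains the segment. So $q$ lies on no further hyperplane if and only if the same is true of the whole segment, and if and only if it is true of its foot $z$. The first coordinate in \eqref{chart} is $z$, and the second is $4T$ times the coordinate of $p$ in $V_\s(1/4)$.

Use the hyperboloid model locally on $F_\s$, and set $P_\s=\sqrt{1+\rho_\s^2}\;z$, a function with values in Minkowski space. It is just the orthogonal projection of the vector $q\in\R^{m,1}$ onto the linear span of the face. Therefore, if $\s\prec\tau$, on $\widehat U_\s\cap\widehat U_\tau$ we have
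\begin{equation}\label{transition}
P_\tau=(P_\s,s),
\end{equation}
while the cone coordinate changes from $(s,y)\in(0,\infty)\times C_\tau$ to $y$. Since $\rho_\tau^2$ is smooth on $C_\tau$, Lemma \ref{lem-smooth}(a) shows that this change of charts is a diffeomorphism.

For each point $\hat p\in\widehat K$ there is a smallest cell $\s(\hat p)$ whose chart contains $\hat p$, namely the one with $I(\s(\hat p))=\{i:t_i(\hat p)<T\}$. If $\hat p\in\widehat U_\tau$, then $\hat p$ lies in the charts of all the cells between $\s(\hat p)$ and $\tau$. Hence all the charts are smoothly compatible. By Lemma \ref{lem-block}(b), the face $F_o$ is a single point $\hat o$. We conclude that $\widehat K\setminus\{\hat o\}$ is a smooth manifold and that $\widehat U_o=V_o(T)$.\smallskip

\noindent\textit{Step 3: the metric.} The open sets
\[
U_\s=\{\hat p\in\widehat U_\s:\ t_j(\hat p)>T/2\ \text{ for all } j\notin I(\s)\}
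\]
still cover $\widehat K$, because $\hat p\in U_{\s(\hat p)}$. Give $U_\s$ the metric \eqref{G}. In terms of the Minkowski form it reads
\[
G_\s=\langle dP_\s,dP_\s\rangle+h_\s .
\]
If $\s\prec\tau$, then $s>T/2$ on $U_\s\cap U_\tau$. By \eqref{transition} and Lemma \ref{lem-metric}(a),
\[
G_\tau=\langle dP_\s,dP_\s\rangle+ds^2+h_\tau=G_\s
\]
on this set. Passing through the cells between $\s(\hat p)$ and $\tau$, as in Step 2, we see that the $G_\s$ define one smooth metric on $\widehat K\setminus\{\hat o\}$.

Let $W$ be the complement in $\widehat K$ of $\{\rho<\sinh r_0\}\subset U_o$. Properties (a) and (b) follow from Lemma \ref{lem-metric}. The projection $W\to K\setminus\{o\}$, followed by the radial retraction onto $Q$, restricts on $\Sigma$ to a map homotopic to the identity, by Lemma \ref{lem-smooth}(c). After a homotopy in a collar it is the identity there. Finally, if $Q$ is orientable, the cubes of $K$ can be given signs so that two cubes sharing a facet have opposite signs. Using these signs on the copies of the oriented manifold $X$ orients $W$.
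\end{proof}

\begin{remark}
Let $Q$ be a closed manifold with a ball removed, and let $\gamma$ be round. A hyperbolic ball then fits into $W$. This recovers Ontaneda's theorem, \cite{On}, that every closed oriented manifold receives a map of degree one from a closed manifold whose curvature is arbitrarily close to $-1$.
\end{remark}

\section{Attaching the cap to a convex boundary}

\subsection{Deformations of a collar}

Let $g=dt^2+g_t$ be a metric on the product of an interval with $\Sigma$, and let $A=\frac12g_t^{-1}\partial_tg_t$. Given functions $t(r)$ and $w(r)$, consider
\begin{equation}\label{ansatz}
\tilde g=dr^2+e^{2w(r)}g_{t(r)},\qquad \theta=t',\qquad\lambda=e^{-w}.
\end{equation}
The shape operator of its slices is $\tilde A=\theta A+w'\,\id$. Every plane has a $\tilde g$-orthonormal basis $\lambda\cos\omega\,X+\sin\omega\,\partial_r$, $\lambda Y$, where $X,Y$ are $g_t$-orthonormal. (If $m=2$, then $\cos\omega=0$ and $X$ is not needed.) The Gauss, Codazzi and Riccati equations, written for both metrics, give
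\begin{align*}
\tilde R(\lambda X,\lambda Y,\lambda Y,\lambda X)&=\lambda^2\big(R(X,Y,Y,X)+\det A\big)-\det\tilde A,\\
\tilde R(\lambda X,\lambda Y,\lambda Y,\partial_r)&=\lambda\theta\,R(X,Y,Y,\partial_t),\\
\tilde R(\partial_r,\lambda Y,\lambda Y,\partial_r)&=\theta^2\big(R(\partial_t,Y,Y,\partial_t)+|AY|^2\big)\\
&\qquad-|\tilde AY|^2-\theta'\langle AY,Y\rangle-w''.
\end{align*}
Norms and products refer to $g_t$, and $\det$ is the determinant of the associated quadratic form on the span of $X$ and $Y$. So the sectional curvature of the plane is
\begin{equation}\label{sect}
\begin{split}
\sect_{\tilde g}={}&(\lambda^2\cos^2\omega+\theta^2\sin^2\omega)\sect_g(\Pi)
+\cos^2\omega\,\big(\lambda^2\det A-\det\tilde A\big)\\
&+\sin^2\omega\,\big(\theta^2|AY|^2-|\tilde AY|^2-\theta'\langle AY,Y\rangle-w''\big),
\end{split}
\end{equation}
where $\Pi$ is a plane containing $Y$ and $\lambda\cos\omega\,X+\theta\sin\omega\,\partial_t$.

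The next lemma is a variant of the collar constructions in \cite{PV,CEG,WZ}.

\begin{lemma}\label{lem-collar}
Let $(M,g)$ have compact convex boundary $\Sigma$, with $\sect_g<C$ at the points of $\Sigma$. For all large $\Lambda$, the metric extends smoothly to $M\cup([0,\infty)\times\Sigma)$, in the form \eqref{ansatz} on the cylinder, so that:
\begin{itemize}
\item[(a)] $\sect<C$ for $r\geq 0$, and $\sect\le-\Lambda^2/2$ for $r\ge\Lambda^{-2}$;
\item[(b)] for $r\ge1$ the metric is $dr^2+e^{2\Lambda r}\gamma$, for some metric $\gamma$ on $\Sigma$;
\item[(c)] if $\Sigma$ is strictly convex, then $\tilde A\ge a_0>0$, with $a_0$ independent of $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Prolong $g$ smoothly past $\Sigma$, and let $t$ be the outward distance from $\Sigma$. There are $\eta,\delta\in(0,1)$ such that $\sect_g\le C-2\eta^2$ and $A\ge-\eta$ for $0\le t\le\delta$. Fix a smooth $\theta:\R\to[0,1]$ with $\theta=1$ for $r\le\delta/2$ and $\theta=0$ for $r\ge\delta$, and let $t(0)=0$. Choose $w$ smooth and convex, with $w=0$ for $r\le0$ and $w'=\Lambda$ for $r\ge\Lambda^{-2}$. Then (b) and (c) are clear.

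Both $\det\tilde A-\theta^2\det A$ and $|\tilde AY|^2-\theta^2|AY|^2$ are at least $(w')^2-2\eta w'$. By \eqref{sect},
\[
\begin{split}
\sect_{\tilde g}\le{}&(\lambda^2\cos^2\omega+\theta^2\sin^2\omega)\sect_g(\Pi)\\
&+|\lambda^2-\theta^2|\,|A|^2+|\theta'|\,|A|+2\eta w'-(w')^2 .
\end{split}
\]
For $0\le r\le\Lambda^{-2}$ we have $\theta=1$ and $\lambda=1+O(\Lambda^{-1})$. Since $2\eta w'-(w')^2\le\eta^2$, the right-hand side is at most $C-\eta^2+O(\Lambda^{-1})$. For $r\ge\Lambda^{-2}$ it is $-\Lambda^2+O(\Lambda)$. This proves (a).
\end{proof}

\subsection{The proof of Theorem \ref{th-main}}

It remains to replace the far part of the cylinder by a cap.

\begin{lemma}\label{lem-close}
Let $\Sigma=\partial Q$ with $Q$ compact, and let $\kappa,\e>0$ and $d\in\R$. Consider a half-infinite cylinder with metric
\[
dr^2+(e^{\kappa r}+d\,e^{-\kappa r})^2\gamma .
\]
For all large $r_1$, its part $\{r\ge r_1\}$ can be replaced, smoothly, by a compact manifold with $|\sect+\kappa^2|<\e$ which satisfies (c) of Theorem \ref{th-cap}.
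\end{lemma}

\begin{proof}
After rescaling we may suppose that $\kappa=1$. On $[r_1,r_1+1]$, use a translate of a fixed cut-off function to change the coefficient $d$ into $-1$. The curvature on $\{r\geq r_1\}$ tends uniformly to $-1$ as $r_1\to\infty$. For $r\ge r_1+1$ the metric is $dr^2+\sinh^2r\,(4\gamma)$. Cut at $r_0=r_1+2$ and attach the manifold of Theorem \ref{th-cap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Apply Lemma \ref{lem-collar} with $-\Lambda^2/2<C$, and then Lemma \ref{lem-close} with $\kappa=\Lambda$, $d=0$ and $\e=\Lambda^2/2$. Discard the components that do not meet $M$. The added part is compact, so the extension is complete.
\end{proof}

\begin{remark}
Corollary \ref{cor-closed} has a version for $\sect\le0$. Suppose that $\partial M$ is strictly convex and that $g$ can be prolonged slightly past $\partial M$ with $\sect\le0$, as is necessary. For $0\le r\le\Lambda^{-2}$ we then have $A>0$, $\theta=1$ and $\lambda\le1$, so each of the three terms of \eqref{sect} is nonpositive. Thus $M$ has a closed extension with $\sect\le0$.
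\end{remark}

\begin{remark}
By \cite{WZ}, a compact manifold with $\sect<0$ whose boundary has at most one negative principal curvature at each point has an asymptotically hyperbolic extension with $\sect<0$. Such an extension is exhausted by compact domains with convex boundary. So these manifolds have closed negatively curved extensions too.
\end{remark}

\part{Closed extensions with pinched curvature}

Lemma \ref{lem-collar} introduces very negative curvature. If $M$ already lies in a complete pinched manifold, this can be avoided.

\begin{theoremA}\label{th-pinched}
Let $0<a\le b$, and let $M$ be a compact domain with smooth convex boundary in a complete manifold without boundary satisfying $-b^2\le\sect\le-a^2$. For every $\e>0$, the manifold $M$ has a closed extension which retracts onto $M$ and satisfies
\[
-b^2-\e\le\sect\le-a^2+\e .
\]
\end{theoremA}

\section{Straightening a pinched end}

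The hypersurfaces parallel to $\partial M$ may be far from umbilical at every distance, as happens in complex hyperbolic space. We first inflate them slowly, which suppresses their intrinsic curvature. Only afterwards do we make them umbilical.

\begin{proof}[Proof of Theorem \ref{th-pinched}]
Since $\Sigma=\partial M$ is convex and the curvature is negative, the outward normal exponential map is a local diffeomorphism on $[0,\infty)\times\Sigma$. Pull the metric back to this cylinder and attach the cylinder to $M$. The metric is $g=dt^2+g_t$, and Riccati comparison gives
\[
a\tanh(at)\le A\le b\coth(bt).
\]
Let $\eta>0$ be small, and choose $t_0$ such that $a-\eta\le A\le b+\eta$ for $t\ge t_0$. We use \eqref{ansatz}, with $t=r$ and $w=0$ for $r\le t_0$, and we continue in two steps. The constants in $O(\eta)$ depend only on $a$ and $b$.\smallskip

\noindent\textit{Step 1.} Keep $\theta=1$. Increase $w$, with $0\le w'\le\eta$ and $|w''|\le\eta$, until $\lambda\le\eta$, and end with $w$ constant. By \eqref{sect},
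\[
\sect_{\tilde g}=(\lambda^2\cos^2\omega+\sin^2\omega)\sect_g(\Pi)-(1-\lambda^2)\cos^2\omega\,\det A+O(\eta).
\]
Up to $O(\eta)$, this is a convex combination of numbers in $[-b^2,-a^2]$.\smallskip

\noindent\textit{Step 2.} Decrease $\theta$ from $1$ to $0$, with $|\theta'|\le\eta$, and put $w'=(1-\theta)a$. Then $\lambda\le\eta$, and $\tilde A=\theta A+(1-\theta)a\,\id$ has its eigenvalues in $[a-\eta,b+\eta]$. Now \eqref{sect} gives
\[
\begin{split}
\sect_{\tilde g}={}&\sin^2\omega\,\Big(\theta^2\sect_g(\Pi)-2\theta(1-\theta)\,a\langle AY,Y\rangle-(1-\theta)^2a^2\Big)\\
&-\cos^2\omega\,\det\tilde A+O(\eta).
\end{split}
\]
Up to $O(\eta)$, this is again a convex combination of numbers in $[-b^2,-a^2]$.\smallskip

The last formula remains valid once $\theta=0$, and from there on the metric is $dr^2+e^{2ar}\gamma$. We take $\eta$ small and conclude by Lemma \ref{lem-close}, with $\kappa=a$ and $Q=M$.
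\end{proof}

\section{Some applications}

\subsection{Convex cocompact manifolds}

A complete open manifold of pinched negative curvature is convex cocompact if it is exhausted by compact domains with smooth convex boundary. Applying Theorem \ref{th-pinched} to such an exhaustion, we obtain a counterpart of the theorem of Brooks, \cite{Br}, in every dimension and for every pinching.

\begin{corollary}
Let $M$ be convex cocompact, with $-b^2\le\sect\le-a^2<0$. There are closed manifolds $N_j$ of the same dimension, with $-b^2-1/j\le\sect\le-a^2+1/j$, such that each compact domain of $M$ embeds isometrically in $N_j$ for all large $j$.
\end{corollary}

\subsection{Totally geodesic boundaries and submanifolds}

\begin{corollary}\label{cor-boundary}
Let $(\Sigma,\gamma)$ be a closed connected manifold with $-b^2\le\sect\le-a^2<0$, and let $\e>0$.
\begin{itemize}
\item[(a)] $(\Sigma,\gamma)$ is a totally geodesic hypersurface, and a retract, of a closed manifold with $-b^2-\e\le\sect\le-a^2+\e$.
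\item[(b)] $(\Sigma,\gamma)$ is the totally geodesic boundary of a compact (orientable) manifold with these curvature bounds if and only if $\Sigma$ bounds a compact (orientable) manifold.
\end{itemize}
\end{corollary}

\begin{proof}
The sectional curvatures of $dr^2+\cosh^2(ar)\gamma$ on $\R\times\Sigma$ are convex combinations of $-a^2$ and of the sectional curvatures of $\gamma$. For (a), apply Theorem \ref{th-pinched} to $[-1,1]\times\Sigma$. For (b), apply Lemma \ref{lem-close} to $[0,\infty)\times\Sigma$.
\end{proof}

\begin{remark}
In this corollary $\Sigma$ is negatively curved, so its Whitehead group vanishes by \cite{FJ}, and the caps of \cite{On} would also serve. The error $\e$ cannot be removed from (b). Every closed orientable hyperbolic $3$-manifold bounds, but D.~Long and A.~Reid, \cite{LR}, showed that some of them are not the totally geodesic boundary of any compact orientable hyperbolic $4$-manifold.
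\end{remark}

M.~Anderson, \cite{An}, proved that every vector bundle over a closed negatively curved manifold has a complete metric of negative curvature; see also \cite{WZ}. We can now realize all these bundles inside closed manifolds.

\begin{corollary}
Let $B$ be a closed connected Riemannian manifold with $\sect<C\le0$, and let $E\to B$ be a vector bundle of positive rank. There is a closed manifold with $\sect<C$ which contains $B$ as a totally geodesic submanifold with normal bundle $E$, and which retracts onto $B$.
\end{corollary}

\begin{proof}
Give $E$ a connection metric and multiply it by $e^{2\Lambda|v|^2}$. The zero section is isometric to $B$. It is totally geodesic, being the fixed set of the isometry $v\mapsto-v$. At its points the conformal factor lowers the curvature of a plane with orthonormal basis $X,Y$ by $2\Lambda(|X^\perp|^2+|Y^\perp|^2)$. Planes close to those tangent to $B$ already have curvature less than $C$. By compactness, for large $\Lambda$ we have $\sect<C$ along $B$, and hence on a thin tube around it. The tube has convex boundary by Riccati comparison, and Corollary \ref{cor-closed} applies.
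\end{proof}

\begin{example}
For every $m\ge5$ and $\e>0$ there is a closed $m$-manifold $N$ with $-4-\e\le\sect\le-1+\e$ that has no metric with $-4<\sect\le-1$. To see this, start from a closed complex hyperbolic surface $S$ and apply Corollary \ref{cor-boundary}(a) repeatedly. Since $S$ is a retract of $N$, the inclusion is nonzero on $H^4(\,\cdot\,;\R)$. If $N$ had a metric with $-4<\sect\le-1$, the inclusion would be homotopic to a harmonic map. By \cite{He,YZ}, a harmonic map from a compact K\"ahler manifold into such a target has rank at most $2$. It would then vanish on $4$-forms, a contradiction.
\end{example}

\part{Closed extensions with Anosov geodesic flow}

The \emph{trapped set} of a compact manifold with boundary consists of the unit vectors whose geodesics remain in the manifold for all times. It is \emph{hyperbolic} if it is a uniformly hyperbolic set for the geodesic flow. We allow it to be empty.

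\begin{theoremA}\label{th-anosov}
Let $(M,g)$ be compact, with strictly convex boundary. The following are equivalent.
\begin{itemize}
\item[(i)] $M$ has a closed extension whose geodesic flow is Anosov.
\item[(ii)] The trapped set of $M$ is hyperbolic, and $M$ lies in the interior of some, possibly incomplete, extension without conjugate points.
\end{itemize}
\end{theoremA}

The implication (i)$\Rightarrow$(ii) follows from the theorem of W.~Klingenberg, \cite{Kl}, that a closed manifold with Anosov geodesic flow has no conjugate points. For the converse we follow the strategy of \cite{CEG}, which is to surround $M$ with very negative curvature and to use the criterion of P.~Eberlein, \cite{Eb}. The criterion says that a closed manifold without conjugate points has Anosov geodesic flow if every normal Jacobi field bounded on $\R$ vanishes. We verify it by estimating the index form.

\section{Positivity of the index form}

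For a normal vector field $V$ along a unit speed geodesic $c$, put
\[
\mathcal I(V)=\int|V'|^2-R(V,\dot c,\dot c,V).
\]
If $V$ is a Jacobi field and $\chi V$ vanishes at the endpoints, an integration by parts gives
\begin{equation}\label{cutoff}
\mathcal I(\chi V)=\int(\chi')^2|V|^2 .
\end{equation}

\begin{lemma}\label{lem-index}
Assume (ii). There are $c_1,C_1>0$ such that, for every unit speed geodesic $c:[\alpha,\beta]\to M$ and every normal field $V$ along it,
\[
\mathcal I(V)\ge c_1\int|V|^2-C_1\big(|V(\alpha)|^2+|V(\beta)|^2\big).
\]
\end{lemma}

\begin{proof}
Let $|\sect_g|\le k$.\smallskip

\noindent\textit{Step 1.} Suppose first that $V(\alpha)=V(\beta)=0$. The first Dirichlet eigenvalue of the Jacobi operator on normal fields is positive on every segment, because there are no conjugate points. Assume that it tends to $0$ along a sequence of segments $c_j$. Their lengths are bounded below, since on a segment of length $l$ the eigenvalue is at least $\pi^2/l^2-k$. Choose eigenfields and parametrizations with $|V_j(0)|=\max|V_j|=1$. Then $V_j''$, and hence $V_j'$, are uniformly bounded. A subsequence converges to a bounded normal Jacobi field $V\neq0$ along a geodesic $c:J\to M$. Here $J$ is a closed interval, and $V$ vanishes at the finite endpoints of $J$.

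If $J=\R$, then $c$ is trapped. The pair $(V,V')$ is a bounded orbit of the linearized flow which is not tangent to the flow direction. This contradicts hyperbolicity.

Otherwise we may suppose that $J$ has a left endpoint $\alpha$. Prolong $c$ slightly beyond $\alpha$ in the extension given by (ii), and prolong $V$ by zero. Let $\chi$ equal $1$ near $\alpha$: we take $\chi=1$ if $J$ is bounded, and a slowly decreasing cut-off otherwise. By \eqref{cutoff}, $\mathcal I(\chi V)$ can be made arbitrarily small. Fix a normal field $Z$ supported near $\alpha$, with $Z(\alpha)=V'(\alpha)\ne0$. Then
\[
\mathcal I(\chi V+\eta Z)=\mathcal I(\chi V)-2\eta|V'(\alpha)|^2+\eta^2\mathcal I(Z),
\]
which is negative for a small $\eta>0$ and a suitable $\chi$. This contradicts the absence of conjugate points.

We have shown that $\mathcal I(V)\ge c_0\int|V|^2$, with a uniform $c_0>0$, for fields vanishing at the endpoints. Since also $\mathcal I(V)\ge\int|V'|^2-k\int|V|^2$, after decreasing $c_0$ we have $\mathcal I(V)\ge c_0\|V\|_{H^1}^2$ for these fields.\smallskip

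\noindent\textit{Step 2.} Fix $l_0>0$ with $2(k+1)l_0^2\le1$. If $\beta-\alpha\le l_0$, then
\[
\int|V|^2\le2l_0|V(\alpha)|^2+2l_0^2\int|V'|^2,
\]
so that $\mathcal I(V)\ge\int|V|^2-2(k+1)l_0|V(\alpha)|^2$.

If $\beta-\alpha\ge l_0$, write $V=V_0+V_1$. Here $V_1$ is obtained by parallel transport of the two boundary values, cut off within distance $l_0/2$ of the respective endpoints. Then $V_0$ vanishes at the endpoints, and $\|V_1\|_{H^1}^2$ is at most a fixed multiple of $|V(\alpha)|^2+|V(\beta)|^2$. The form $\mathcal I$ is uniformly bounded on $H^1$. So Step 1 and the Cauchy--Schwarz inequality give
\[
\mathcal I(V)\ge\tfrac12c_0\|V_0\|_{H^1}^2-C_0\|V_1\|_{H^1}^2
\]
with a uniform $C_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-anosov}]
Assume (ii), and fix $C>0$ with $\sect_g<C$. Let $N$ be the closed extension constructed in the proof of Theorem \ref{th-main}, with $Q=M$, with $\Lambda$ large and with $r_1\ge3$. Put $M^+=M\cup\{0\le r\le\Lambda^{-2}\}$. Then $\sect<C$ on $N$, and $\sect\le-\Lambda^2/2$ outside $M^+$. The constants below do not depend on $\Lambda$.

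Let $c:\R\to N$ be a unit speed geodesic. By Lemma \ref{lem-collar}(c), while $c$ is in the collar $0\le r\le3$ we have
\begin{equation}\label{convex}
\ddot r\ge a_0(1-\dot r^2).
\end{equation}
Thus, after $c$ leaves $M$ or $M^+$ in either time direction, $r$ increases until it reaches $3$. In particular, the components of $c^{-1}(N\setminus M^+)$ have length at least $2$.

Call \emph{passage} the closure $P$ of a component of $c^{-1}(M^+\setminus M)$. On $P$ the function $r$ is convex, so its total variation is at most $2\Lambda^{-2}$. Hence $|\dot r|\ge\Lambda^{-1}$ for a time at most $2\Lambda^{-1}$. By \eqref{convex}, $|\dot r|\le\Lambda^{-1}$ for a time $O(\Lambda^{-1})$. So $P$ has length $O(\Lambda^{-1})$. It is adjacent to an interval $P'\subset c^{-1}(N\setminus M^+)$ of length $\Lambda^{-1}$, and the intervals $P'$ of distinct passages are disjoint.

Let $V$ be a compactly supported normal field along $c$, and set
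\[
\mathcal E=\int_{c^{-1}(N\setminus M)}|V'|^2+\Lambda^2\int_{c^{-1}(N\setminus M^+)}|V|^2,\qquad
\mathcal B=\sum_P\max_P|V|^2 .
\]
For each passage,
\[
\max_P|V|^2\le2\Lambda\int_{P'}|V|^2+2\,|P\cup P'|\int_{P\cup P'}|V'|^2 .
\]
Summing over the passages gives $\mathcal B\le C_2\Lambda^{-1}\mathcal E$. Every finite endpoint of a component of $c^{-1}(M)$ belongs to a passage, and each passage contains at most one such endpoint. Applying Lemma \ref{lem-index} to these components, we obtain
\[
\mathcal I(V)\ge c_1\int_{c^{-1}(M)}|V|^2+\tfrac12\mathcal E-(C_1+C)\mathcal B .
\]
For large $\Lambda$ the last two terms add up to at least $\frac14\mathcal E+\mathcal B$. Therefore
\begin{equation}\label{coercive}
\mathcal I(V)\ge c_2\int_\R|V|^2,\qquad c_2=\min\{c_1,1\}.
\end{equation}

In particular $N$ has no conjugate points. Let $V$ be a bounded normal Jacobi field, and let $\chi$ be a compactly supported cut-off function equal to $1$ near $0$. Apply \eqref{cutoff} and \eqref{coercive} to $\chi(\cdot/L)V$. As $L\to\infty$ the index form tends to $0$, so $V=0$. By Eberlein's criterion, the geodesic flow of $N$ is Anosov.
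\end{proof}

\begin{thebibliography}{DJW}

\bibitem[An]{An} M. T. Anderson, \emph{Metrics of negative curvature on vector bundles}. Proc. Amer. Math. Soc. \textbf{99} (1987), 357--363.

\bibitem[Be1]{Be1} I. Belegradek, \emph{Aspherical manifolds with relatively hyperbolic fundamental groups}. Geom. Dedicata \textbf{129} (2007), 119--144.

\bibitem[Be2]{Be2} I. Belegradek, \emph{An assortment of negatively curved ends}. J. Topol. Anal. \textbf{5} (2013), 439--449.

\bibitem[Br]{Br} R. Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}. Invent. Math. \textbf{86} (1986), 461--469.

\bibitem[CD]{CD} R. Charney, M. W. Davis, \emph{Strict hyperbolization}. Topology \textbf{34} (1995), 329--350.

\bibitem[CEG]{CEG} D. Chen, A. Erchenko, A. Gogolev, \emph{Riemannian Anosov extension and applications}. J. \'Ec. polytech. Math. \textbf{10} (2023), 945--987.

\bibitem[Da]{Da} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}. Ann. of Math. \textbf{117} (1983), 293--324.

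\bibitem[DJW]{DJW} M. W. Davis, T. Januszkiewicz, S. Weinberger, \emph{Relative hyperbolization and aspherical bordisms}. J. Differential Geom. \textbf{58} (2001), 535--541.

\bibitem[Eb]{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}. J. Differential Geom. \textbf{8} (1973), 437--463.

\bibitem[FJ]{FJ} F. T. Farrell, L. E. Jones, \emph{$K$-theory and dynamics. I}. Ann. of Math. \textbf{124} (1986), 531--569.

\bibitem[GL]{GL} M. Gromov, H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}. Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem[GT]{GT} M. Gromov, W. Thurston, \emph{Pinching constants for hyperbolic manifolds}. Invent. Math. \textbf{89} (1987), 1--12.

\bibitem[He]{He} L. Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}. Duke Math. J. \textbf{62} (1991), 601--611.

\bibitem[HM]{HM} M. W. Hirsch, B. Mazur, \emph{Smoothings of piecewise linear manifolds}. Annals of Mathematics Studies 80, Princeton University Press, 1974.

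\bibitem[Kl]{Kl} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}. Ann. of Math. \textbf{99} (1974), 1--13.

\bibitem[LR]{LR} D. D. Long, A. W. Reid, \emph{On the geometric boundaries of hyperbolic $4$-manifolds}. Geom. Topol. \textbf{4} (2000), 171--178.

\bibitem[MR]{MR} J. J. Millson, M. S. Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups. I}. Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 103--123.

\bibitem[Mu]{Mu} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}. Ann. of Math. \textbf{72} (1960), 521--554.

\bibitem[On1]{On} P. Ontaneda, \emph{Riemannian hyperbolization}. Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{131} (2020), 1--72.

\bibitem[On2]{On2} P. Ontaneda, \emph{Normal smoothings for smooth cube manifolds}. Asian J. Math. \textbf{20} (2016), 709--724.

\bibitem[Per]{Per} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}. In: Comparison Geometry, MSRI Publ. 30, Cambridge University Press, 1997, 157--163.

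\bibitem[PV]{PV} S. Pigola, G. Veronelli, \emph{The smooth Riemannian extension problem}. Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020), 1507--1551; arXiv:1606.08320.

\bibitem[WZ]{WZ} W. Wang, J. Zhu, \emph{The metric extension problem under positive and negative curvature conditions}. Preprint (2026), arXiv:2609.21518.

\bibitem[YZ]{YZ} S.-T. Yau, F. Zheng, \emph{Negatively $1/4$-pinched Riemannian metric on a compact K\"ahler manifold}. Invent. Math. \textbf{103} (1991), 527--535.

\end{thebibliography}

\end{document}
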